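\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{frem}[lemma]{Final remark}
\newcommand{\rz}{\mathbb R}
\newcommand{\ez}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\qed}{\hspace*{\fill}$\Box$\par\medskip}

\begin{document}

\title{\bf Spaces with unconditional basis are at distance at most $n^{5/9+\eps}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that any two $n$-dimensional normed spaces with $1$-unconditional basis are at
Banach--Mazur distance at most $C_\eps n^{5/9+\eps}$. This improves the exponent $2/3$
obtained by Lindenstrauss and Szankowski. The isomorphism is orthogonal up to a rescaling
of the two bases, and for such maps the exponent $5/9$ is best possible. In particular,
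these maps cannot give the conjectured exponent $1/2$. We also show that the exponent
$1/2$ is correct when the distance is replaced by the product of the two volume ratios.
\end{abstract}

\section*{Introduction}

Lozanovskii's theorem \cite{LO} places the unit ball of an $n$-dimensional space with
unconditional basis between a cube and a cross-polytope of comparable volume radius.
Junge \cite{JU} extended the outer approximation to proportional subspaces and applied it
to the hyperplane problem, which has since been solved by Klartag and Lehec \cite{KL}.
Much less is known about comparing two spaces with unconditional basis with each other.
All spaces below are real, and unconditional means $1$-unconditional. As usual
$d(X,Y)=\inf\|T\|\,\|T^{-1}\|$, over all isomorphisms $T:X\to Y$.

\medskip\noindent
{\bf Distance problem:} {\it How large can $d(X,Y)$ be for $n$-dimensional spaces $X$ and
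$Y$ with unconditional basis? Is the right order close to $\sqrt n$?}
\medskip

For arbitrary spaces the order is $n$, by Gluskin \cite{GL2}. For spaces with symmetric
basis it is $\sqrt n$. This is due to Gluskin \cite{GL1} up to a logarithmic factor, and
to Tomczak-Jaegermann \cite{TJ1} without it. The same exponent has been conjectured for
unconditional bases; see \cite{TJ2,GM} for the history and \cite{LSZ} for a recent survey
of Banach--Mazur distances. The known general result is from \cite{LS}.

\begin{theorem}[Lindenstrauss--Szankowski]
There is a constant $\alpha\le 2/3$ such that $d(X,Y)\le C_\eps n^{\alpha+\eps}$ for all
$\eps>0$ and all $n$-dimensional spaces $X,Y$ with unconditional basis.
\end{theorem}

To our knowledge the value of $\alpha$ in \cite{LS} has not been determined, and $2/3$ is
the best explicit exponent. The usual way to get such estimates is to rescale the two
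bases and apply an orthogonal matrix. We therefore let $d_o(X,Y)$ be the infimum of
$\|T\|\,\|T^{-1}\|$ over all $T=D_1UD_2$, where $U$ is orthogonal and $D_1,D_2$ are
invertible diagonal matrices with respect to the given bases. Our main result is the
following.

\begin{theorem}
For every $\eps>0$ and all $n$-dimensional spaces $X,Y$ with unconditional basis one has
\[ d(X,Y)\le d_o(X,Y)\le C_\eps\, n^{5/9+\eps}. \]
\end{theorem}

The exponent $5/9$ is not an artefact of our estimates.

\begin{theorem}
For every $\eps>0$ and every $n$ there are $n$-dimensional spaces $X,Y$ with unconditional
basis such that $d_o(X,Y)\ge c_\eps\, n^{5/9-\eps}$.
\end{theorem}

Thus the largest value of $d_o$ is $n^{5/9+o(1)}$, and the conjecture is false for
rescaled orthogonal maps. Theorem 3 does not disprove it for $d$ itself, where the
exponent remains between $1/2$ and $5/9$.

The situation is different for volumes. Let ${\rm vr}(X,Y)$ be the infimum of
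$(|B_X|/|T(B_Y)|)^{1/n}$ over all invertible linear $T$ with $T(B_Y)\subset B_X$. The product
\[ v(X,Y)={\rm vr}(X,Y)\,{\rm vr}(Y,X)
 =\inf_{T:X\to Y,\ S:Y\to X}\frac{\|T\|\,\|S\|}{|\det T\det S|^{1/n}} \]
is Khrabrov's modified distance \cite{KH}. It is at most $d(X,Y)$.

\begin{theorem}
For every $\eps>0$ and all $n$-dimensional spaces $X,Y$ with unconditional basis one has
${\rm vr}(X,Y)\,{\rm vr}(Y,X)\le C_\eps\, n^{1/2+\eps}$.
\end{theorem}

The pair $\ell_2^n$, $\ell_\infty^n$ shows that this exponent is optimal.

Lozanovskii's normalization and block orthogonal matrices are the classical tools of the
subject, see \cite{GL1,TJ1,LS}, and we use both. The gain comes from the choice of the
blocks. We take them among the sets whose indicator functions have almost minimal norm.
This fails in one range of the parameters, where we use random blocks and a duality
lemma for random sets. The spaces in theorem 3 are random in the spirit of \cite{GL2}.
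One of them is built from the sliding windows of a random code, and the property of the
code that we need is a form of list recovery, cf.\ \cite{GI}.

\section*{Proofs}

We identify our spaces with $\rz^n$ by means of the given bases. We write $|x|_p$ for the
$\ell_p$-norm, $1_A$ for the indicator of a set $A$, and $X_I$ for the span of
$(e_i)_{i\in I}$. Put
\[ \ell=\log_2 n,\qquad \nu=n^{1/18}, \]
so that $n^{5/9}=\nu^{10}$ and $\sqrt n=\nu^9$. The dimension is always large, $C$ and $c_0$ denote
positive absolute constants, and $A\lesssim B$ means $A\le n^{o(1)}B$. We start with
Lozanovskii's lemma \cite{LO}, which is lemma 1 in \cite{JU}.

\begin{lemma}
For every unconditional norm on $\rz^n$ there are positive vectors $w,w'$ with
$\|w\|\le1$, $\|w'\|_*\le1$ and $w_iw'_i=1/n$ for all $i$.
\end{lemma}

It will be enough to match large coordinate subspaces.

\begin{lemma}
Let $\delta$ be $d_o$ or $v$, and let $\theta\ge0$, $0<\eta<1$. Suppose that for all large
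$n$ and all $n$-dimensional $X,Y$ with unconditional basis there are $I,J$ with
$|I|=|J|\ge n^{1-\eta}$ and $\delta(X_I,Y_J)\le n^{\theta+\eta}$. Then
$\delta(X,Y)\lesssim n^{\theta+3\eta}$ for all such pairs.
\end{lemma}

\noindent{\bf Proof:} Apply the assumption repeatedly to the unused coordinates, until
boundedly many are left. This splits both spaces into $K\lesssim n^\eta$ pieces. Take the
direct sum of the maps on the pieces, each normalized to have norm one. By
unconditionality a direct sum of $K$ maps has norm at most $K$ times the largest of their
norms. Hence we lose a factor $K^2$. \qed

\begin{lemma}
Let $X$ be $n$-dimensional with unconditional basis. After rescaling the basis there is
a set $I$ with $|I|\ge n/(C\ell)$ such that $X_I$ has the following properties.
\begin{enumerate}
\item[i)] $|x|_1/n\le\|x\|\le|x|_\infty$.
\item[ii)] The numbers $\|e_i\|$ differ by at most a factor $2$.
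\item[iii)] For every integer $k\le n/\ell^4$ there are at least $n/(k\ell^4)$ disjoint
sets $\si\subset I$ of cardinality $k$ with
\[ \|1_\si\|\le C\ell\,k\,/\max\{\|1_A\|_*: A\subset I,\ |A|\le k\}. \]
The same holds with the norm and the dual norm interchanged.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof:} Lemma 1 gives i). Since then $1/n\le\|e_i\|\le1$, we obtain ii) on a
set $I$ of cardinality $n_1\ge n/(2\ell)$.

For a power of two $s\le|I|$, let $\beta(s)$ be the least norm of the indicator of an
$s$-subset of $I$. Choose a maximal disjoint family of $s$-subsets of norm at most
$2\beta(s)$. If its union has fewer than $n_1/(8\ell^2)$ points, remove the union from $I$.
This at least doubles $\beta(s)$. Repeat this for all $s$ and for both norms as long as
possible. Each $\beta(s)$ ranges in an interval of ratio $n$, so there are at most
$2\ell(\ell+1)$ removals. At least $n_1/2$ points survive, and in the end every family
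covers at least $n_1/(8\ell^2)$ points.

Let $m$ be the maximum in iii). A unit vector has $\ell_1$-mass $m$ on $k$ coordinates,
so for some $r\le k$ its $r$-th largest coordinate is at least $m/(C\ell r)$. Hence
$\beta(s)\le C\ell s/m$ for a power of two $s\le k$. Form unions of $\lceil k/s\rceil$ sets
of the corresponding family and trim them to cardinality $k$. The dual statement is
proved in the same way. \qed

From now on we consider a sequence of pairs $X,Y$ with $n\to\infty$, and we pass to
subsequences freely. We replace both spaces by the subspaces from lemma 3, keeping the
value of $n$. The properties i)--iii) are preserved if we pass to the dual and multiply
its unit ball by $n$. Neither $d_o$ nor $v$ changes when both spaces are dualized.
We may assume that
\[ m_X(s)=\lim\ \log_\nu\max\{\|1_A\|_{X^*}:|A|\le\nu^s\},\qquad 0\le s\le18, \]
exists uniformly in $s$, and likewise for $Y$ and the normalized duals. The function
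$m_X$ is nondecreasing, $m_X(s)-s$ is nonincreasing, and $s\le m_X(s)\le18$. Put
\[ \om_X(s)=m_X(s)-s/2,\qquad \Omega_X(t)=\max_{s\ge t}\om_X(s),\qquad \om_X=\Omega_X(0). \]
A vector of $B_X$ with constant value on a support of size $\nu^s$ has Euclidean norm
$\lesssim\nu^{\om_X(s)}$. The Euclidean radius of $B_X$ is $\nu^{\om_X+o(1)}$.
By ii), every basis vector has norm $\nu^{-m_X(0)+o(1)}$. Estimating
$|x|_2^2\le|x|_1|x|_\infty$ in $X$ and in its normalized dual, we get
\begin{equation}\label{rad}
\om_X+\om_{X^*}\le27 .
\end{equation}

Our maps are of the following kind. Choose disjoint sets $\si_1,\dots,\si_K$ of
coordinates of $X$ and $\si'_1,\dots,\si'_K$ of coordinates of $Y$, called {\it cells}, with
common cardinality $k=\nu^{\mu+o(1)}$ and $Kk=n^{1-o(1)}$. We call $\mu$ their {\it size}.
The {\it cellwise map} $T$ sends $\rz^{\si_r}$ to $\rz^{\si'_r}$ by a fixed orthogonal matrix
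$U_k$. A {\it flat pair} consists of $x\in B_X$ and $y\in B_{Y^*}$ with the following
properties. Both are multiples of indicator functions. They are supported in, and meet, corresponding
families of $\nu^\kappa$ cells. Each of them has the same number of points in each of these
cells. For a flat pair we write $c=\kappa+\mu$.

\begin{lemma}
The matrices $U_k$ can be chosen so that both $U_k$ and $U_k^{-1}$ satisfy
\begin{equation}\label{rip}
|\langle Ux,y\rangle|\le C(\log 2k)^3k^{-1/2}\big(|x|_2|y|_1+|x|_1|y|_2\big).
\end{equation}
For every cellwise map $T$ one then has
\begin{equation}\label{flat}
\|T\|\lesssim\sup_{\text{flat pairs}}\nu^{-c/2}\big(|x|_2|y|_1+|x|_1|y|_2\big),
\end{equation}
and the same holds for $T^{-1}$ with $X$ and $Y$ interchanged.
\end{lemma}

\noindent{\bf Proof:} Let $U$ be Haar distributed. Concentration on the sphere and the
usual net argument show that, with positive probability,
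$|\langle Ux,y\rangle|\le C\sqrt{s\log(2k)/k}$ for all $s$ and all unit vectors $x,y$ with
at most $s$ nonzero coordinates. For general $x$ let $x^{(r)}$ consist of the coordinates
whose rank in decreasing order of modulus lies in $[2^r,2^{r+1})$. Then $|x^{(r)}|_2\le|x|_2$
and $2^{r/2}|x^{(r)}|_2\le|x|_1$. Decomposing $y$ in the same way and summing gives
(\ref{rip}), which is symmetric in $x$ and $y$.

To get (\ref{flat}), apply (\ref{rip}) in each cell. Coordinates smaller than $n^{-4}$ are
negligible. Split the others into dyadic level sets, and sort the cells according to the
dyadic numbers of points of the two level sets in them. This reduces the estimate to
$C\ell^4$ flat pairs, for which the sum over the cells is the right hand side of
(\ref{flat}). \qed

We say that $T$ has {\it exponent at most} $P$ if $\|T\|\lesssim\nu^P$. For a single cell,
(\ref{rip}) shows that
\begin{equation}\label{dense}
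T\text{ has exponent at most }\max(\om_X,\om_{Y^*})-9 .
\end{equation}
Cells in $Y$ are called {\it best} if their indicators have norm $\lesssim\nu^{\mu-m_Y(\mu)}$.
By lemma 3 there are best cells of every size, in $Y$ as well as in $X$.

\begin{lemma}
Let $T:X\to Y$ be cellwise, with arbitrary cells in $X$ and best cells of size $\mu$ in $Y$.
Put $m'=m_Y(\mu)$.
\begin{enumerate}
\item[a)] $T$ has exponent at most $\max(P_X,Q_X)$, where
\[ P_X=\Omega_X(m'-\mu)-m'/2,\qquad Q_X=18-(m'+m_Y(0))/2 . \]
\item[b)] $T$ has exponent at most $18-\om_Y(\mu)$.
\item[c)] If $0\le g\le m'-\mu$, then $\|T\|\lesssim\nu^{-g-\mu/2}\max\|1_V\|_{X^*}$, where $V$
runs over the unions of at most $\nu^g$ cells.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof:} For a flat pair we have
\[ |y|_1\lesssim\nu^{\min(0,c-m')},\qquad |y|_\infty\lesssim\nu^{-m_Y(0)},\qquad |x|_1\le n . \]
Since $|y|_2^2\le|y|_1|y|_\infty$, the second term in (\ref{flat}) is $\lesssim\nu^{Q_X}$. Let
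$\nu^s$ be the cardinality of the support of $x$, so that $s\ge c-\mu$. The first term has
exponent at most $\om_X(s)-c/2+\min(0,c-m')$. For $s\ge m'-\mu$ this is at most
$\om_X(s)-m'/2$. For $s<m'-\mu$ it is at most
\[ m_X(s)+\mu/2-m'\le\om_X(m'-\mu)-m'/2 . \]
This proves a). Part b) follows from $\Omega_X(t)\le18-t/2$ and $m_Y(0)\ge m'-\mu$.

For c), estimate the $\ell_2$-norms in (\ref{rip}) by $\ell_1$-norms. A vector in $B_{Y^*}$
has total $\ell_1$-mass at most one, and mass $\lesssim\nu^{-g}$ in each cell. \qed

The quantities $P_Y,Q_Y$ are defined by interchanging $X$ and $Y$. They control $T^{-1}$ when
the cells in $X$ are best.

The next two lemmas deal with random cells. We denote by $V_q$ a random subset which
contains each point independently with probability $q$.

\begin{lemma}
There are a set $I'$ of $n^{1-o(1)}$ coordinates of $X$ and numbers
$\Lambda\in[n^{-C},n^C]$, $q_*\in[1/n,1]$ such that, for $V_q\subset I'$,
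\[ \ez\|1_{V_q}\|_X\lesssim\Lambda\sqrt{qn}\quad(q\ge1/n),\qquad
 \ez\|1_{V_q}\|_{X^*}\lesssim\frac q{q_*}\,\frac{\sqrt{q_*n}}{\Lambda}\quad(q\ge q_*). \]
\end{lemma}

\noindent{\bf Proof:} At first $V=V_q$ is a subset of all the coordinates. Let $x(V)\in B_X$
and $y(V)\in B_{X^*}$ be nonnegative vectors depending on $V$. Put
$\bar x_i=\ez(x_i(V)\mid i\in V)$ and $\bar y_i=\ez(y_i(V)\mid i\in V)$. We claim that
\begin{equation}\label{pair}
q\sum_i\bar x_i\bar y_i\le C\ell .
\end{equation}
Indices with $\min(\bar x_i,\bar y_i)<n^{-3}$ contribute at most $1$, so we ignore them.

Colour the coordinates independently and uniformly with $L=\lceil C\ell\rceil$ colours, and
let $R$ be the first colour class. Let $V'$ agree with $V$ on $R$ and be resampled
independently outside $R$. Fix $i$ and condition on $i\in R\cap V$. The function
$\varphi=x_i(V)/\bar x_i$ is a density, bounded by $n^4$, with respect to the product law of the
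other coordinates of $V$. Hence ${\rm Ent}(\varphi)\le4\ln n$. Relative entropy with respect
to a product measure is superadditive over the colour classes. Therefore
$F=\ez(\varphi\mid R,V\cap R)$ satisfies $\ez F\ln F\le4(\ln n)/L$. By Pinsker's inequality
$\ez|F-1|\le1/8$ if $C$ is large, and so $F\ge1/2$ with probability at least $3/4$. The same
holds for $y_i(V')/\bar y_i$. Since $V$ and $V'$ are independent given $R$ and $V\cap R$,
\[ \ez\big(x_i(V)y_i(V')\mid i\in R\cap V\big)\ge\bar x_i\bar y_i/8 . \]
The conditioning event has probability $q/L$ and $\langle x(V),y(V')\rangle\le1$. This
proves (\ref{pair}).

Now apply lemma 1 to the unconditional norm
\[ w\mapsto\max_q\,(qn)^{-1/2}\,\ez\|w1_{V_q}\|_X , \]
where $q$ runs over the powers of two in $[1/n,1]$. The weights lie between $n^{-C}$ and
$n^C$. On a set $I_1$ of $n^{1-o(1)}$ coordinates we thus have $1/\Lambda\le w_i\le2/\Lambda$ and
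$w'_i\ge\Lambda/(2n)$ for some $\Lambda$. This gives the first assertion on every subset
of $I_1$.

The dual unit ball is the convex hull of the vectors
$(qn)^{-1/2}\ez(y(V_q)1_{V_q})=(q/n)^{1/2}\bar y$, where $y$ takes values in $B_{X^*}$. Hence
there are one value $q_*$, a nonnegative $y$ and a subset $I'\subset I_1$ with
$|I'|\ge|I_1|/(C\ell)$ on which $\bar y_i\ge\Lambda/(C\ell\sqrt{q_*n})$. Choose $x(V)$ norming for
$1_{V\cap I'}$. Then (\ref{pair}) gives
\[ \ez\|1_{V_{q_*}\cap I'}\|_{X^*}=q_*\sum_{i\in I'}\bar x_i\le C\ell^2\sqrt{q_*n}/\Lambda . \]
For $q\ge q_*$, split $V_q$ at random into $\lceil q/q_*\rceil$ parts. \qed

\begin{lemma}
Assign the points of $I'$ independently and uniformly to $K\le n$ classes. Let $\|\cdot\|$ be
an unconditional norm and $W(j)=\max_{|A|\le j}\|1_A\|$. With probability $1-o(1)$, for every $j$
every union $V$ of $j$ classes satisfies
\[ \|1_V\|\le2\,\ez\|1_{V_{j/K}}\|+C\ell\,W(j). \]
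\end{lemma}

\noindent{\bf Proof:} Put $s=\lceil3j\ln n\rceil$ and $\beta=W(s)/s$. A nonnegative vector $y$ in
the dual ball has fewer than $s$ coordinates larger than $\beta$. Hence $\|1_V\|\le W(s)+Z$,
where $Z=\sup_y\sum_{i\in V}\min(y_i,\beta)$.

For a fixed choice of $j$ classes, $V$ has the law of $V_{j/K}$, and $Z/\beta$ is a
self-bounding function of independent variables. Therefore
$\ez e^{Z/\beta}\le\exp((e-1)\ez Z/\beta)$, see \cite[Theorem 6.12]{BLM}. It follows that
$Z\le2\ez Z+\beta s$ except with probability $e^{-s}\le n^{-3j}$. There are at most $n^j$ choices,
and $W(s)\le C\ell W(j)$. \qed

\noindent{\bf Proof of theorem 2:} Suppose the theorem is false. By lemma 2 there is a
sequence of pairs with the following property.
\begin{quote}
Whenever a cellwise map has exponent at most $P$ and its inverse has exponent at most $P'$,
then $P+P'>10$.
\end{quote}
We derive a contradiction in four steps.

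\medskip\noindent{\it Step 1: first consequences.}
By (\ref{dense}) and (\ref{rad}), either $\om_X+\om_Y>28$ or $\om_{X^*}+\om_{Y^*}>28$. Passing to
the duals if necessary, we assume the first. Let $\om_X(\cdot)$ and $\om_Y(\cdot)$ attain their
maxima at $a$ and $b$. By symmetry we assume $a\le b$. Put
\[ M=m_X(a),\quad h=M-a,\quad N=m_Y(b),\quad g=N-b,\quad m=m_X(a+g). \]
Then $m_X(0)\ge h$, $m_Y(0)\ge g$, and
\begin{equation}\label{D}
2\om_X+2\om_Y=(M+h)+(N+g)>56 .
\end{equation}
Using best cells of size $\mu$ in both spaces, lemma 5 b) gives
\begin{equation}\label{same}
\om_X(\mu)+\om_Y(\mu)<26\qquad\text{for all }\mu .
\end{equation}
For $\mu=b$, the exponent of $T$ is at most $18-\om_Y$. Moreover $P_Y\le\om_Y-m_X(b)/2$ and
$Q_Y\le18-\om_X$. In view of (\ref{D}) this forces
\begin{equation}\label{S}
h\le M\le m_X(b)<16 .
\end{equation}
For $\mu=a$, lemma 5 c) bounds the exponent of $T$ by $m-g-a/2$. Lemma 5 b) bounds that of
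$T^{-1}$ by $18-M+a/2$. Hence, using (\ref{D}) for the second inequality,
\begin{equation}\label{A}
m>M+g-8,\qquad m+N+h>48 .
\end{equation}

\medskip\noindent{\it Step 2: $m>16$.}
Suppose $m\le16$. Then (\ref{D}), (\ref{S}) and (\ref{A}) give
\[ h>14,\qquad N>16,\qquad 6<g<10,\qquad \om_Y+h>28-a/2>27 . \]
Apply lemma 6 and write $\Lambda=\nu^{-z+o(1)}$, $q_*n=\nu^{c_*+o(1)}$ and $f=z-c_*/2$. For
$c\ge c_*$, a random subset of $I'$ of expected cardinality $\nu^{c+o(1)}$ has expected dual norm
$\lesssim\nu^{c+f}$. The dual norm of an indicator is at least the cardinality of the set, and
at least $\nu^{h-o(1)}$ if the set is nonempty. Therefore
\begin{equation}\label{f}
f\ge0,\qquad c_*+f\ge h>14 .
\end{equation}

Let $0<\mu\le b$. Assign the points of $I'$ at random to classes of expected cardinality
about $2\nu^\mu$, and trim the classes to cells of size $\mu$. We may assume that lemma 7 holds for the
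norms of $X$ and $X^*$. In $Y$ we take best cells.

We estimate $T^{-1}$ by (\ref{flat}). Let $y\in B_Y$, $x^*\in B_{X^*}$ be a flat pair on $\nu^\kappa$
cells. Lemmas 6 and 7 give
\[ |x^*|_1\lesssim\nu^{c/2-z}+\nu^{\kappa-h}. \]
We also have $|x^*|_2\lesssim\nu^{c/2-h}$, $|y|_1\le\nu^{18}$ and
$|y|_2\lesssim\nu^{\min(\om_Y,18-\kappa/2)}$. Thus $T^{-1}$ has exponent at most
\[ \max(\om_Y-z,\ 18-h). \]

First take $\mu=b$. The exponent of $T$ is at most $18-\om_Y$, and $36-\om_Y-h<9$. Hence $z<8$,
that is, $c_*+2f<16$. By (\ref{f}) this gives $f<2$, and also $z>7+f/2$.

Now take $\mu=16-f-g$. Then $0<\mu<b$ and $g+\mu\ge c_*$. By lemmas 6 and 7, a union of at most
$\nu^g$ cells has dual norm $\lesssim\nu^{g+\mu+f}+\nu^{m_X(g)}\lesssim\nu^{16}$. By lemma 5 c), $T$ has
exponent at most $16-g-\mu/2=8+f/2-g/2$. But
\[ (8+f/2-g/2)+(\om_Y-z)<1+N/2\le10,\qquad (8+f/2-g/2)+(18-h)<10 . \]
This is a contradiction, so $m>16$.

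\medskip\noindent{\it Step 3: the case $N\ge16$.}
Call $\mu$ {\it admissible} if $m_X(\mu)\ge16$ and $m_X(\mu)+N\ge32$. Any number larger than an
admissible one is admissible. By step 2, (\ref{S}) and (\ref{A}), the number $\mu_0=a+g$ is
admissible, and in fact $m+N>32+a$.

Let $\mu$ be admissible and write $m_\mu=m_X(\mu)$, $m'=m_Y(\mu)$. Then $\mu>b$ by (\ref{S}), so
$m'\ge N$. Use best cells of size $\mu$ in both spaces. We have $Q_X\le18-\om_Y$ and
$Q_Y\le18-(m_\mu+h)/2\le18-\om_X$. Consequently
\[ Q_X+Q_Y<8,\qquad Q_X+P_Y\le18-\frac{m_\mu}2\le10,\qquad
 P_X+Q_Y\le18-\frac{N+m_\mu-M}2<10 . \]
So $P_X+P_Y>10$. This means that there are $s\ge m'-\mu$ and $s'\ge m_\mu-\mu$ with
\begin{equation}\label{star}
\om_X(s)+\om_Y(s')>10+\frac{m_\mu+m'}2 .
\end{equation}

Now suppose $N\ge16$, and apply (\ref{star}) with $\mu=\mu_0$. Then $s\ge b-a$ and
\[ \om_X(s)+\om_Y>10+(m+N)/2>26+a/2 . \]
If $s\le b$, then $\om_X(s)\le\om_X(b)+a/2$, which contradicts (\ref{same}). So $s>b$. Let $t$
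maximize $\om_X(\cdot)$ on $[b,18]$. Then $\om_X(t)+\om_Y>26$, and
\[ 18-t/2\ge\om_X(t)>10+(m-g)/2>18-g/2 . \]
Thus $t<g$, and $m_Y(t)-t\ge N-g=b$.

Use best cells of size $t$ in both spaces. Then $P_X\le\om_X(t)-8$ and $Q_X\le18-\om_Y$. The inverse
has exponent at most $18-\om_X(t)$. Both sums are at most $10$, a contradiction.

\medskip\noindent{\it Step 4: the case $N<16$.}
Now (\ref{A}) gives $h>14$ and
\begin{equation}\label{mu}
\mu_0<8+m-h<12 .
\end{equation}
Let $\mu\ge10$ be admissible, with $s,s'$ as in (\ref{star}). The monotonicity of $m_X(s)$ and of
$m_X(s)-s$ gives
\[ \om_X(s)\le m_\mu-\frac{m'-\mu}2\quad(s\le\mu),\qquad
 \om_X(s)\le9+\frac{m_\mu-\mu}2\quad(s\ge\mu). \]
The same bounds hold for $\om_Y(s')$ with $m_\mu$ and $m'$ interchanged. We claim that $s,s'<\mu$.
\begin{itemize}
\item If $s,s'\ge\mu$, then (\ref{star}) gives $\mu<8$.
\item If $s\ge\mu\ge s'$, it gives $m'-m_\mu>2$, although $m_\mu\ge16$.
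\item If $s\le\mu\le s'$, it gives $\om_X(s)>1+(m_\mu+\mu)/2$. For $s\le b$, (\ref{S}) yields
$\om_X(s)<16-(m'-\mu)/2$, hence $m_\mu+m'<30$. For $s\ge b$, (\ref{same}) yields
$\om_X(s)<26-N+s/2$. Averaging this with $\om_X(s)\le18-s/2$ gives $\om_X(s)<22-N/2$, hence
$m_\mu+N+\mu<42$. Both conclusions contradict the admissibility of $\mu\ge10$.
\end{itemize}
This proves the claim. Now (\ref{star}) and $s\ge m'-\mu$ give
\begin{equation}\label{last}
\om_X(s)>10+m_\mu-\frac{m'+\mu}2,\qquad m_X(s)>10+m_\mu-\mu .
\end{equation}
For $\mu=10$ the second inequality is impossible, because $s<\mu$. Therefore $10$ is not
admissible, and $\mu_0>10$.

Take $\mu=\mu_0$. The first inequality in (\ref{last}) and $\om_X(s)\le m-s/2$ give
$s<m'+\mu_0-20<10$. The second one and (\ref{mu}) then give $m_X(10)>h+2>16$. By (\ref{A}),
\[ m_X(10)+N>50-m\ge32 . \]
So $10$ is admissible after all. This contradiction completes the proof. \qed

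We now construct the spaces for theorem 3. Let $r=\lfloor\log_2\nu^{10}\rfloor$ and
$L=\lceil\ell^7\rceil$. Attach to each $j\le n$ an independent uniform word of $rL$ bits. For
$0\le t\le r(L-1)$, let $\lambda_t(j)$ be the subword in the positions $t+1,\dots,t+r$. The fibres of
$\lambda_t$ are the {\it blocks} of the $t$-th partition. The $L$ partitions with $r\mid t$ are
independent, and we call them {\it principal}. Independently, let $\mathcal S$ be a family of $n^2$
independent copies of $V_q\subset\{1,\dots,n\}$ with $q=\nu^{-8}$.

Writing $B_\infty^A$ for the unit cube of $\rz^A$, define
\begin{align*}
B_X&={\rm conv}\Big(B_\infty^n\ \cup\ \nu^{14}B_1^n\ \cup\bigcup_{\Sigma\in\mathcal S}\nu^6B_\infty^\Sigma\Big),\\
B_Y&={\rm conv}\Big(B_\infty^n\ \cup\bigcup_{B\text{ block}}\nu^{10}B_\infty^B\Big).
\end{align*}
Coordinates of $X$ are denoted by $i$ and those of $Y$ by $j$. A matching is a set of pairs
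$(i,j)$ in which no $i$ and no $j$ is repeated.

\begin{lemma}
With probability $1-o(1)$ all blocks have between $\nu^8/2$ and $4\nu^8$ points, all sets in
$\mathcal S$ have at most $2\nu^{10}$ points, and the following holds.
\begin{enumerate}
\item[a)] For every matching with at least $n/\ell^3$ pairs there is $\Sigma\in\mathcal S$ such that
the set of partners of the points of $\Sigma$ has at least $\nu^{10}/(2\ell^3)$ elements, and at most
$\ell^2$ of them in each block.
\item[b)] Let $|A|\le\Delta\le n$, with $\Delta$ an integer. For all but $C\ell^3$ principal
partitions, at most $\Delta/\ell^3$ points of $A$ lie in blocks $B$ with
$|A\cap B|>\ell^4\max(1,\Delta\nu^{-8})$.
\item[c)] For every matching, all but $C\ell^3$ principal partitions $t$ have the following property.
For any sets $F_w$, $w\in\{0,1\}^r$, each a union of at most $4\nu^6$ members of $\mathcal S$, at most
$n/\ell^3$ pairs $(i,j)$ of the matching satisfy $i\in F_{\lambda_t(j)}$.
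\end{enumerate}
\end{lemma}

\noindent{\bf Proof:} We use Chernoff's bounds. In particular, a sum of independent indicators with mean
$E$ is at least $u\ge E$ with probability at most $(eE/u)^u$. The cardinality estimates are immediate.

For a), fix the blocks and the matching. Each member of $\mathcal S$ works with probability at least
$1/2$. The failure probability is thus at most $2^{-n^2}$, and there are at most $(n+1)^n$ matchings.

For b) we may assume $\Delta\ge\ell^4$. Fix $A$ and one partition. The labels of the blocks in question
form a set $H$ with $|H|\le\min(\Delta/\ell^4,\nu^8)$. For fixed $H$, the expected number of points of $A$
with label in $H$ is at most $2\Delta\nu^{-2}$. This number exceeds $\Delta/\ell^3$ with probability at most
$n^{-\Delta/(10\ell^3)}$. There are at most $n^{\Delta/\ell^4}$ sets $H$, so the partition fails with
probability at most $n^{-\Delta/(20\ell^3)}$. Put $R=\lceil60\ell^3\rceil$. The probability that $R$ principal
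partitions fail is at most $L^Rn^{-3\Delta}$. Now sum over the at most $(n+1)^\Delta$ sets $A$, and over $\Delta$.

For c), fix $\mathcal S$, the matching and the sets $F_w$. The events $i\in F_{\lambda_t(j)}$ are independent,
and the sum of their probabilities is at most $\max|F_w|\le8\nu^{16}$. More than $n/\ell^3$ of them occur with
probability at most $n^{-n/(10\ell^3)}$. The sets $F_w$ can be chosen in at most $\exp(C\nu^{16}\ell)$ ways. So one
partition fails with probability at most $n^{-n/(20\ell^3)}$, and we conclude as in b). \qed

\noindent{\bf Proof of theorem 3:} Fix $X,Y$ as in lemma 8. Let $T=D_1UD_2:X\to Y$ and $S=T^{-1}$.
We may assume $\|T\|=1$ and $\|S\|\le n$. The matrix $T_{ji}S_{ij}=U_{ji}^2$ is doubly stochastic, and its
entries below $n^{-2}$ have sum at most $1$. For the other entries, $|T_{ji}|$ and $|S_{ij}|$ lie between
$n^{-C}$ and $n^C$. Hence there are $\alpha,\beta>0$ and a bipartite graph $\Gamma$ which carries mass at least
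$c_0n/\ell^2$ and on whose edges
\[ \beta\le|T_{ji}|<2\beta,\qquad \alpha\le|S_{ij}|<2\alpha . \]
Let $\Delta=\nu^d$ be its maximal degree. Then $\alpha\beta\Delta\le1$, and therefore, with a smaller $c_0$,
\[ |\Gamma|\ge c_0n\Delta/\ell^2,\qquad \alpha\beta\Delta\ge c_0/\ell^2 . \]
Define $\tau$ and $\si$ by $\|T\|=\beta\sqrt\Delta\,\nu^\tau$ and $\|S\|=\alpha\sqrt\Delta\,\nu^\si$. We have to show that
$\tau+\si\ge10$. Here and below, relations between exponents hold up to $o(1)$.

By unconditionality and Khintchine's inequality, nonnegative $x\in B_X$ and $y\in B_{Y^*}$ satisfy
\begin{equation}\label{kh}
\sqrt2\,\|T\|\ge\max\Big\{\sum_jy_j\Big(\sum_iT_{ji}^2x_i^2\Big)^{1/2},\
 \sum_ix_i\Big(\sum_jT_{ji}^2y_j^2\Big)^{1/2}\Big\},
\end{equation}
and similarly for $S$. A vector belongs to $B_{Y^*}$ if it has $\ell_1$-norm at most $1$ and mass at most
$\nu^{-10}$ on each block. It belongs to $B_{X^*}$ if it has $\ell_1$-norm at most $1$, coordinates at most
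$\nu^{-14}$, and mass at most $\nu^{-6}$ on each $\Sigma\in\mathcal S$.

\medskip\noindent{\it Lower bounds for $T$.}
By K\"onig's theorem $\Gamma$ is a union of $\Delta$ matchings, and one of them has at least $n/\ell^3$ edges. Let
$\Sigma$ be given by lemma 8 a), and let $A$ be its set of partners. Taking $x=\nu^61_\Sigma$ and
$y=1_A/(2\nu^{10}\ell^2)$ in (\ref{kh}) gives $\tau\ge6-d/2$.

Next take $x=(1,\dots,1)$ and the same formula for $y$, with a random set $A=V_q$, $q=\nu^{-8}$. Then $y\in B_{Y^*}$
except with probability $o(n^{-10})$. There are $n^{1-o(1)}$ vertices $i$ of degree $\nu^{d-o(1)}$. For each of them,
the square root of the number of its neighbours in $A$ has expectation
$\gtrsim\min(\nu^{d-8},\nu^{(d-8)/2})$. The second sum in (\ref{kh}) gives $\tau\ge\min(d,8)/2$. Altogether
\begin{equation}\label{T1}
\tau\ge\max\big(6-d/2,\ \min(d,8)/2\big).
\end{equation}

For an edge $e=(i,j)$, let $\nu^{w_t(e)}$ be the number of neighbours of $i$ in the block of the $t$-th partition
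containing $j$. Put $w^*(e)=\max_tw_t(e)\le8$, and let $w$ be a median of $w^*$ on $\Gamma$. Some vertex $i$ lies on
$\nu^{d-o(1)}$ edges with $w^*\le w$. Their other endpoints form a set $A$ with at most $\nu^w$ points in each block.
With $x=\nu^{14}e_i$ and $y=\min(1/|A|,\nu^{-10-w})1_A$ we obtain
\begin{equation}\label{T2}
\tau\ge14+\min(0,d-w-10)-d/2 .
\end{equation}

\medskip\noindent{\it A good partition.}
For each block $B$, construct a set $F_B$ greedily, starting from the empty set. As long as some
$\Sigma\in\mathcal S$ contains more than $\nu^{2+d}$ neighbours of $B$ outside $F_B$, add $\Sigma$ to $F_B$. Since $B$ has
at most $4\nu^{8+d}$ neighbours, this stops after at most $4\nu^6$ steps.

Apply lemma 8 b) to the neighbourhood of each $i$, and lemma 8 c) to each of the $\Delta$ matchings. Averaging over
the principal partitions, we find one of them, $t_1$, such that all but $Cn\Delta/\ell^3=o(|\Gamma|)$ edges
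$e=(i,j)$ satisfy
\begin{equation}\label{good}
w_{t_1}(e)\le\max(0,d-8),\qquad i\notin F_B ,
\end{equation}
where $B$ is the block of this partition containing $j$.

\medskip\noindent{\it The case $d\le8$.}
Some block $B$ of the partition $t_1$ lies on $\nu^{8+d-o(1)}$ edges satisfying (\ref{good}). Their endpoints in $X$
form a set $A$ of cardinality $\nu^{8+d-o(1)}$, and $|A\cap\Sigma|\le\nu^{2+d}$ for all $\Sigma\in\mathcal S$. We test $S$ with
\[ \nu^{10}1_B\in B_Y,\qquad \tfrac14\nu^{-\max(14,8+d)}1_A\in B_{X^*}. \]
This gives $\si\ge10+\min(0,d-6)-d/2$. Together with (\ref{T1}) we get $\tau+\si\ge10$, both for $d\le6$ and for
$6\le d\le8$.

\medskip\noindent{\it The case $d>8$.}
For fixed $i$, the neighbours of $i$ in a block of the partition $t$ are split into two parts by the next bit. Each
part lies in a block of the partition $t+1$. Therefore
$w_{t+1}(e)\ge w_t(e)-\log_\nu\ell^{10}$ for all but $|\Gamma|/\ell^{10}$ edges. The same holds with $t$ and $t+1$
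interchanged. There are at most $C\ell^8$ partitions. So for all but $o(|\Gamma|)$ edges, every step of the sequence
$t\mapsto w_t(e)$ is $o(1)$.

At least $|\Gamma|/3$ edges have this property and satisfy both (\ref{good}) and $w^*(e)\ge w$. For such an edge, move
from a partition where $w^*(e)$ is attained to $t_1$. On the way we meet a partition with
$w_t(e)=\min(w^*(e),d-8)$. By the pigeonhole principle there are a single $t$ and a number $w'$ with
\[ \min(w,d-8)\le w'\le\min(8,d-8) \]
such that $w_t(e)=w'$ for $n^{-o(1)}|\Gamma|$ edges.

Put $c=8+d-w'$, so that $c\ge16$ and $c\ge d$. Some block $B$ of the partition $t$ lies on $\nu^{8+d-o(1)}$ of these edges.
Hence there is a set $A$ of at least $\nu^{c-o(1)}$ vertices, each with $\nu^{w'+o(1)}$ neighbours in $B$. In particular
$c\le18$. We test $S$ with
\[ \nu^{10}1_B\in B_Y,\qquad \min(1/|A|,\nu^{-16}/2)\,1_A\in B_{X^*}, \]
and obtain
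\[ \si\ge10+w'/2-d/2=14-c/2 . \]
If $w\ge d-8$, then $c=16$ and $\si\ge6$, while $\tau\ge4$ by (\ref{T1}). Otherwise $w\le w'$, and (\ref{T2}) gives
\[ \tau\ge c-4-d/2\ge c/2-4 . \]
In both cases $\tau+\si\ge10$. Thus $\|T\|\,\|T^{-1}\|\ge n^{5/9-o(1)}$. \qed

\noindent{\bf Proof of theorem 4:} By lemma 2 it suffices to consider a sequence of pairs prepared as after lemma 3.
We have to find coordinate subspaces of dimension $n^{1-o(1)}$ and orthogonal maps between them, one in each
direction, whose exponents have sum at most $9$. The two maps need not be inverse to each other.

A single cell gives such maps by (\ref{dense}) and (\ref{rad}), unless $\om_X+\om_Y>27$ or $\om_{X^*}+\om_{Y^*}>27$. By
duality we may assume the first inequality. Then $\om_{X^*}<\om_Y$ by (\ref{rad}). From $X$ to $Y$ take a cellwise map
with best cells in $Y$, of a size at which $\om_Y(\cdot)$ is maximal. By lemma 5 b) it has exponent at most
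$18-\om_Y$. From $Y$ to $X$ use the same coordinates as a single cell. By (\ref{dense}) this map has exponent at most
$\om_Y-9$. \qed

\begin{frem}
For every invertible matrix $T$, the rows and columns of the matrix $(T_{ji}(T^{-1})_{ij})$ sum to one. The proof of
theorem 3 uses the form of $T$ only to know that this matrix is nonnegative. So any improvement of the exponent
in theorem 2 must come from isomorphisms for which it has negative entries. We do not know whether such maps give a
smaller distance for the spaces of theorem 3.
\end{frem}

\noindent 2020 Mathematics Subject Classification: 46B07, 46B15, 52A21, 52A23.

\noindent Key words: Unconditional basis, Banach--Mazur distance, volume ratio.

\end{document}
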